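\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\mz}{\mathbb{Z}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dy}{\,d^{\times}y}
\newcommand{\GR}{\Gamma_{\mathbb{R}}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mylemma}[mytheo]{Lemma}
\newtheorem{mycoro}[mytheo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine, up to constant factors, the norm of the spectral large sieve for $SL_3(\mz)$ Hecke--Maass cusp forms with Langlands parameters in a box of bounded size. The length of summation is arbitrary, and the box may meet the Weyl chamber walls. More generally, we find the order of magnitude of the $j$-th eigenvalue of the large sieve, for all $j$ up to a fixed proportion of its rank.
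\end{abstract}

\title{The eigenvalues of the spectral large sieve for $SL_3(\mz)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The large sieve measures how close the Hecke eigenvalues of a family of automorphic forms come to being orthogonal. For the classical families on $GL_1$ and $GL_2$, its norm is essentially the number of forms plus the length of summation. In higher rank there are general inequalities \cite{DK, Ve, TZ, PT}, which are sharp for very short or very long sums. This article concerns the spectral family on $SL_3(\mz)$, which was studied in \cite{Bl, Y1, BB1, Y2}.

To describe these results we need some notation. For a Hecke--Maass cusp form $F$ on $SL_3(\mz)$, write $\lambda_F(m,n)$ for its Hecke eigenvalues and $\omega_F = \mathrm{Res}_{s=1} L(s, F \otimes \overline{F})$. Write $\mu_F = (\mu_1,\mu_2,\mu_3)$ for its Langlands parameters, listed by decreasing imaginary part. Given $K \geq 1$ and $\tau \in \mr^3$ with $\tau_1 \geq \tau_2 \geq \tau_3$ and $\tau_1+\tau_2+\tau_3=0$, put
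\begin{equation}
\cF = \cF(\tau,K) = \{ F : \|\im \mu_F - \tau\|_{\infty} \leq K \},
\end{equation}
\begin{equation}
T = 1+\tau_1-\tau_3, \qquad U = 1+\min(\tau_1-\tau_2,\ \tau_2-\tau_3), \qquad D = T^2 U.
\end{equation}
Thus $U$ measures the distance to the nearest wall. When $K$ is a large constant, $\cF$ has $\asymp D$ elements (compare \cite{LM} and \cite[Theorem 1]{Bl}; this also follows from our proofs). With $|\ba|$ denoting the $\ell^2$ norm, let $\Delta(N)$ be the maximum over $|\ba|=1$ of the Hermitian form
\begin{equation}
\label{eq:form1}
\sum_{F \in \cF} \frac{1}{\omega_F} \Big| \sum_{N \leq n \leq 2N} a_n \lambda_F(1,n) \Big|^2 .
\end{equation}

The strongest bounds that we know of in the literature are due to Blomer and Buttcane and to Young.
\begin{mytheo}[\cite{BB1}, \cite{Y2}]
\label{thm:old}
Let $K$ be fixed and $U \asymp T$, so that $D \asymp T^3$. Then
\begin{align}
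\label{eq:BB}
\Delta(N) &\ll (T^3 + T^2 N)^{1+\varepsilon}, \\
\label{eq:Young}
\Delta(N) &\ll (T^5 + N + T^2 N^{2/3})^{1+\varepsilon}.
\end{align}
\end{mytheo}
The bound \eqref{eq:BB} comes from the Kuznetsov formula, and it covers the Eisenstein series too. Young obtains \eqref{eq:Young} by combining \eqref{eq:BB} with duality and the Rankin--Selberg functional equation. The lower bounds in \cite{BB1, Y2} are produced by Eisenstein series. They leave open whether the cusp forms obey the ideal bound $T^3+N$.

Our first result gives the order of magnitude of $\Delta(N)$, with no $\varepsilon$ and no condition on $\tau$.
\begin{mytheo}
\label{thm:norm}
For all $\tau$ and all $N \geq 1$,
\begin{equation}
\label{eq:norm}
\Delta(N) \ll_K D + N + \min\big(TN,\ (DN)^{2/3}\big).
\end{equation}
There is an absolute constant $K_0$ such that the matching lower bound holds, for all $\tau$ and $N$, whenever $K \geq K_0$.
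\end{mytheo}
In the setting of Theorem \ref{thm:old}, with $K \geq K_0$, this reads
\begin{equation}
\Delta(N) \asymp
\begin{cases}
T^3, & 1 \leq N \leq T^2, \\
TN, & T^2 \leq N \leq T^3, \\
T^2 N^{2/3}, & T^3 \leq N \leq T^6, \\
N, & T^6 \leq N.
\end{cases}
\end{equation}
This saves a power of $T$ over Theorem \ref{thm:old} when $T^{1+\delta} \leq N \leq T^{9/2-\delta}$. At $N=T^3$, for instance, $T^{5+\varepsilon}$ becomes $T^4$. It also shows that the ideal bound holds only when $N \ll T^2$ or $N \gg T^6$.

On a wall, where $U=1$, the answer is $D+N+(DN)^{2/3}$. This is exactly the shape of Heath-Brown's large sieve for cubic characters \cite{HB}, whose kinship with the present family was noticed in \cite{Y2}. Heath-Brown's bound was shown to be sharp by Dunn and Radziwi\l\l\ \cite{DR} under GRH, and by de Faveri, Dunn and Hoffstein \cite{FDH} unconditionally. Another family that is not perfectly orthogonal was found by Iwaniec and Li \cite{IL}.

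Since orthogonality fails, one would like to know in how many directions it fails, and by how much. Our main theorem answers this, and it allows all the coefficients $\lambda_F(m,n)$. Theorem \ref{thm:norm} is the case $j=1$. For the classical large sieve, the eigenvalues were studied by Ramar\'e \cite{Ra} and by Boca and Radziwi\l\l\ \cite{BR}.
\begin{mytheo}
\label{thm:main}
Let $\sigma_1 \geq \sigma_2 \geq \dots$ be the eigenvalues, followed by zeros, either of \eqref{eq:form1} or of
\begin{equation}
\label{eq:form2}
\sum_{F \in \cF} \frac{1}{\omega_F} \Big| \sum_{m^2 n \leq 2N} a_{m,n} \lambda_F(m,n) \Big|^2 .
\end{equation}
For all $\tau$ and all $N \geq 1$, only $O_K(\min(D,N))$ of the $\sigma_j$ are nonzero, and
\begin{equation}
\label{eq:main}
\sigma_j \ll_K B(j) := D + N + \min\Big(TN,\ \frac{(DN)^{2/3}}{j^{1/3}}\Big) \qquad (j \geq 1).
\end{equation}
There are absolute constants $K_0, c_0>0$ such that, for $K \geq K_0$,
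\begin{equation}
\label{eq:mainlower}
\sigma_j \gg B(j) \qquad \text{for } 1 \leq j \leq \max\big(1,\ c_0 \min(D,N)\big).
\end{equation}
\end{mytheo}

The large eigenvalues are therefore too sparse to affect any moment below the third.
\begin{mycoro}
\label{cor:moments}
For $1 \leq p < 3$ we have $\sum_j \sigma_j^p \ll_{K,p} \min(D,N) (D+N)^p$. In particular,
\begin{equation}
\label{eq:HS}
\sum_{F, F' \in \cF} \frac{1}{\omega_F \omega_{F'}} \Big| \sum_{N \leq n \leq 2N} \lambda_F(1,n) \overline{\lambda_{F'}(1,n)} \Big|^2 \ll_K DN(D+N).
\end{equation}
The range of $p$ is best possible: if $K \geq K_0$ and $N=D$, then $\sum_j \sigma_j^3 \asymp_K D^4 \log 2D$.
\end{mycoro}

Young \cite[Section 8]{Y2} asks whether $T^2N$ may be replaced by $TN$ in the version of \eqref{eq:BB} that includes the Eisenstein series. The answer is yes. The spectral measure $d\pi$ is recalled in Section \ref{section:spectral}.
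\begin{mycoro}
\label{cor:full}
For all $\tau$ and all $N \geq 1$,
\[
\int_{\|\im \mu_\pi - \tau\|_\infty \leq K} \frac{1}{\omega_\pi} \Big| \sum_{N \leq n \leq 2N} a_n \lambda_\pi(1,n) \Big|^2 d\pi \ll_{K,\varepsilon} \big(D + (TN)^{1+\varepsilon}\big) |\ba|^2 .
\]
\end{mycoro}

Like Young, we start on the dual side. We then compare the dual form with the integral of $|\sum_F b_F F|^2$ against the number of primitive vectors of length $\ll (N/D)^{1/3}$ in a lattice. This number is unusually large only for lattices that contain a dense plane. The mass that cusp forms place on such lattices is controlled, through the dual lattice, by the trace of the large sieve itself. The result is a self-improving inequality, and no Kloosterman sums appear. Bounding Fourier coefficients by unfolding and counting is a classical idea (see \cite[Theorem 3.2]{Iw}). Venkatesh \cite{Ve} used the geometry of fundamental domains to prove a large sieve on $GL_n$, and Nelson \cite[Section 19]{Ne} also unfolds against sums over lattice vectors.

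The large eigenvalues are detected by the harmonics $\chi(n)n^{it}$. The functional equation of $L(s, F \otimes \chi)$ turns a sum of length $N$ into a sum of some shorter length $J$. When there are many more than $J$ harmonics, a large amount of mass is forced into a space of dimension $O(J)$.

Implied constants are absolute unless indicated by a subscript, with two exceptions. They may always depend on $\varepsilon$, and in Sections \ref{section:forms} and \ref{section:upper} they may depend on $K$.

\section{Preliminaries}
\subsection{Maass forms and $L$-functions}
A general reference for this section is \cite[Chapters 6 and 7]{Go}. Let $\GR(s) = \pi^{-s/2}\Gamma(s/2)$. We choose the sign of $\mu_F$ so that $L(s,F) = \sum \lambda_F(1,n) n^{-s}$ has the gamma factor $\prod_i \GR(s+\mu_i)$.

Consider triples $\mu$ with sum zero, listed by decreasing imaginary part. Call $\mu$ \emph{admissible} if it lies in $i\mr^3$ or is a permutation of $(\beta+it,-\beta+it,-2it)$ with $0<\beta \leq 5/14$ and $t \in \mr$. By unitarity and the bounds of Kim and Sarnak \cite{KS}, every $\mu_F$ is admissible, and
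\begin{equation}
\label{eq:KS}
|\lambda_F(1,p)| \leq p^{5/14} + 1 + p^{-5/14}.
\end{equation}

Put $\gamma(s,\mu,\mu') = \prod_{i,j} \GR(s+\mu_i+\overline{\mu_j'})$. The function
\[
L(s, F \otimes \overline{F}) = \sum_{n \geq 1} \frac{r_F(n)}{n^s}, \qquad r_F(n) = \sum_{d^3m^2l=n} |\lambda_F(m,l)|^2,
\]
is holomorphic apart from a simple pole at $s=1$. Its product with $\gamma(s,\mu_F,\mu_F)$ is invariant under $s \mapsto 1-s$.

If $\chi$ is a primitive character modulo $q$ of parity $\kappa \in \{0,1\}$, then $L(s, F \otimes \chi)$ is entire and
\begin{equation}
\label{eq:twistFE}
L(\tfrac12+s, F \otimes \chi) = \epsilon_\chi q^{-3s} L(\tfrac12-s, \overline{F} \otimes \overline{\chi}) \prod_{i=1}^3 g_\kappa(s+\mu_i),
\qquad
g_\kappa(s) = \frac{\GR(\frac12+\kappa-s)}{\GR(\frac12+\kappa+s)}.
\end{equation}
Here $\epsilon_\chi$ has modulus one and does not depend on $F$.

\subsection{Whittaker functions}
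For $y=(y_1,y_2) \in \mr_{>0}^2$ write $\det y = y_1^2y_2$ and $d^\times y = dy_1 dy_2/(y_1y_2)$. For admissible $\mu$, let $y_1y_2W_\mu(y)$ be the spherical Whittaker function. We scale it so that Stade's formula (\cite{St}, \cite[Proposition 2]{Bl}) takes the form
\begin{equation}
\label{eq:Stade}
\int W_\mu \overline{W_{\mu'}} \, (\det y)^s \dy = \frac{\GR(3)}{\GR(3s)} \, \frac{\gamma(s,\mu,\mu')}{\gamma(1,\mu,\mu)^{1/2} \gamma(1,\mu',\mu')^{1/2}} .
\end{equation}
By \cite[Section 2]{Bl} we have $|W_\mu(y_1,y_2)| = |W_\mu(y_2,y_1)|$, and $y_1^{b_1}y_2^{b_2}W_\mu(y)$ is bounded for any $b_1,b_2>5/14$. In particular, \eqref{eq:Stade} converges absolutely for $\re s > 5/7$. We abbreviate $W_F = W_{\mu_F}$ and $W_* = W_{i\tau}$.

\begin{mylemma}
\label{lemma:Whittaker}
Let $\mu$ be admissible and $\rho = \|\im \mu - \tau\|_\infty$. If $\rho \leq K$ and $\frac34 \leq a \leq 3$, then
\begin{equation}
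\label{eq:Wmoments}
\int |W_\mu|^2 (\det y)^a \dy \ll_K D^{a-1}, \qquad \Big| \int W_\mu \overline{W_*} \det y \dy \Big| \gg_K 1.
\end{equation}
For every $\rho$ and every $\psi \in C_c^\infty(\mr_{>0})$,
\begin{equation}
\label{eq:Wdecay}
\int W_\mu \overline{W_*} \, \psi\Big(\frac{\det y}{D}\Big) \dy \ll_\psi D^{-1}(1+\rho)^{-10}.
\end{equation}
\end{mylemma}
\begin{proof}
Stirling's formula gives $|\GR(x+it)| \asymp (1+|t|)^{(x-1)/2} e^{-\pi|t|/4}$ for $\frac{1}{28} \leq x \leq 4$. So the first integral in \eqref{eq:Wmoments} is $\asymp \prod_{i<j}(1+|\im(\mu_i-\mu_j)|)^{a-1} \asymp_K D^{a-1}$.

Next take $s=1+it$ and $\mu'=i\tau$ in \eqref{eq:Stade}. In each factor $\gamma$ the powers in Stirling's formula cancel, because the nonzero real parts of $\mu$ are opposite and occur with the same imaginary part. Put $u_i = t+\im \mu_i$. Then \eqref{eq:Stade} has modulus $\asymp |\GR(3+3it)|^{-1} e^{-\pi \Theta/4}$, where
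\[
\Theta = \sum_{i,j} |u_i-\tau_j| - \sum_{i<j} \big(|u_i-u_j| + |\tau_i-\tau_j|\big) = \int_{\mr} \big( \#\{i: u_i \leq x\} - \#\{i: \tau_i \leq x\} \big)^2 dx .
\]
The expression being squared is an integer in $[-3,3]$, and its absolute value has integral $\sum_i |u_i-\tau_i|$. Hence
\[
\sum_i |u_i-\tau_i| \leq \Theta \leq 3 \sum_i |u_i-\tau_i|.
\]
Taking $t=0$ gives the second bound in \eqref{eq:Wmoments}. For $|t| \leq \rho/8$ we find that \eqref{eq:Stade} is $\ll e^{-\pi(\rho-4|t|)/4} \leq e^{-\pi\rho/8}$. For all $t$ it has modulus at most $1$, by Cauchy's inequality. Now \eqref{eq:Wdecay} follows on inserting the Mellin inversion formula $\psi(x) = \frac{1}{2\pi} \int \widetilde{\psi}(-1-it) x^{1+it} dt$.
\end{proof}

\subsection{Fourier expansions}
Let $\Gamma = SL_3(\mz)$. Let $\Gamma_P$ be the subgroup of matrices with bottom row $(0,0,\pm1)$, and $\Gamma_\infty$ the upper triangular unipotent subgroup. These groups act on the space $\mathfrak{h}^3$ of matrices
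\[
z = \begin{pmatrix} 1 & x_2 & x_3 \\ & 1 & x_1 \\ & & 1 \end{pmatrix} \begin{pmatrix} y_1y_2 & & \\ & y_1 & \\ & & 1 \end{pmatrix},
\qquad dz = dx_1\,dx_2\,dx_3 \frac{d^\times y}{(y_1y_2)^2}.
\]
Set $\cX = \Gamma \backslash \mathfrak{h}^3$ and $\cY = \Gamma_P \backslash \mathfrak{h}^3$. The rows of $(\det y)^{-1/3} z$ span a lattice $\Lambda_z$ of covolume one. The last row $v_z$ has length $(\det y)^{-1/3}$. The cosets $\Gamma_P \backslash \Gamma$ correspond to the pairs $\pm v$ of primitive vectors of $\Lambda_z$.

For a function $\phi$ on $\cY$, put $\phi_m(x_2,y) = \int_0^1\int_0^1 \phi(z) e(-mx_1)\,dx_1dx_3$. Suppose that $\phi_0=0$, and that $g \geq 0$ is a function on $\cY$ independent of $x_1$ and $x_3$. Then
\begin{equation}
\label{eq:ParsevalY}
\int_{\cY} g |\phi|^2 dz = \frac12 \sum_{m \geq 1} \int \int_0^1 g \, |\phi_m(x_2,y)|^2 \, dx_2 \frac{d^\times y}{(y_1y_2)^2}.
\end{equation}
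This is Parseval's formula in $(x_3,x_1)$, followed by unfolding the $GL_2(\mz)$-orbit of each frequency $(0,m)$.

We normalize each cusp form $F$ to have norm one in $L^2(\cX)$. After multiplying it by a constant of modulus one, we have $F_0=0$ and
\begin{equation}
\label{eq:Fourier}
F_m(x_2,y) = c \, \omega_F^{-1/2} y_1y_2 \sum_{n \neq 0} \lambda_F(m,|n|) W_F(my_1,|n|y_2) e(nx_2) \qquad (m \geq 1).
\end{equation}
The constant $c>0$ is absolute. This follows from \eqref{eq:Stade} on taking the residue of the Rankin--Selberg integral at $s=1$.

\subsection{The spectral decomposition}
\label{section:spectral}
The symbol $\int d\pi$ denotes the sum over all cusp forms together with the following two families of Eisenstein series. We suppress absolute constants; see \cite[Section 3.1]{BB2}.
\begin{itemize}
\item The minimal parabolic series are indexed by $\mu \in i\mr^3$ of sum zero, with Lebesgue measure. They have $\lambda_\pi(1,n) \ll n^\varepsilon$ and $\omega_\pi = \prod_{i<j} |\zeta(1+\mu_i-\mu_j)|^2$.
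\item The maximal parabolic series are indexed by $t \in \mr$, with Lebesgue measure, and by an even Hecke--Maass cusp form $u$ on $SL_2(\mz)$. Here $\mu_\pi$ is a permutation of $(it+it_u,it-it_u,-2it)$, and
\[
\lambda_\pi(1,n) = \sum_{d_1d_2=n} \lambda_u(d_1) d_1^{-it} d_2^{2it}, \qquad \omega_\pi = L(1,\mathrm{sym}^2 u) |L(1+3it,u)|^2 .
\]
\end{itemize}
In both cases $\lambda_\pi(1,n) \ll n^{7/64+\varepsilon}$ by \cite{KS}. Also $\omega_\pi^{-1} \ll (1+\|\mu_\pi\|_\infty)^{\varepsilon}$, by the standard zero-free regions and \cite{HL, HR}.

Let $f$ be a smooth function on $\mr_{>0}^2$ that decays faster than any power of $y_1+y_2+y_1^{-1}+y_2^{-1}$. For a finite sequence $\ba$ put
\begin{equation}
\label{eq:Poincare}
\varphi(z) = y_1y_2 \sum_{n \geq 1} a_n f(y_1,ny_2) e(x_1+nx_2), \qquad P(z) = \sum_{\gamma \in \Gamma_\infty \backslash \Gamma} \varphi(\gamma z).
\end{equation}
Parseval's formula for $P$ is the spectral side of the Kuznetsov formula of \cite{Bl}. It gives
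\begin{equation}
\label{eq:spectral}
\int_{\cX} |P|^2 dz \asymp \int \frac{h(\mu_\pi)}{\omega_\pi} \Big| \sum_n a_n \overline{\lambda_\pi(1,n)} \Big|^2 d\pi,
\qquad h(\mu) = \Big| \int f \overline{W_\mu} \dy \Big|^2 .
\end{equation}

\subsection{Sums of eigenvalues}
Let $G$ be a nonnegative Hermitian form on a finite-dimensional Hilbert space. Write $S_j(G)$ for the sum of its $j$ largest eigenvalues, so that $S_j(G) = \tr G$ once $j$ is at least the rank. By Ky Fan's principle, $S_j(G)$ is the maximum of $\sum_l G(\bb_l)$ over orthonormal systems of at most $j$ vectors. Hence $S_j$ is monotone and subadditive in $G$.

The average $S_j(G)/j$ is nonincreasing in $j$, and is at least the $j$-th eigenvalue. For a linear map $\alpha$, the minimax principle gives $S_j(G \circ \alpha) \leq \|\alpha\|^2 S_j(G)$.

\section{Hermitian forms and relations between them}
\label{section:forms}
For $\bb = (b_F) \in \mc^{\cF}$ define
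\begin{align*}
G_1(N;\bb) &= \sum_{N \leq n \leq 2N} \Big| \sum_{F \in \cF} b_F \omega_F^{-1/2} \lambda_F(1,n) \Big|^2, \\
G(X;\bb) &= \sum_{m^2n \leq X} \Big| \sum_{F \in \cF} b_F \omega_F^{-1/2} \lambda_F(m,n) \Big|^2 .
\end{align*}
A matrix and its transpose have the same nonzero singular values. So $G_1(N)$ has the same nonzero eigenvalues as \eqref{eq:form1}, and $G(2N)$ has the same nonzero eigenvalues as \eqref{eq:form2}. Since $G_1(N) \leq G(2N)$, it suffices to prove upper bounds for $G$ and lower bounds for $G_1$. The rank of $G(X)$ is at most $\min(|\cF|,2X)$.

For a function $g \geq 0$ of moderate growth on $\cX$, define a third form, and also a measure, by
\[
\cI[g](\bb) = \int_{\cX} g \, \Big| \sum_{F \in \cF} b_F F \Big|^2 dz, \qquad d\nu = \sum_{F \in \cF} |F(z)|^2 dz .
\]
Then $\cI[1](\bb) = |\bb|^2$ and $\tr \cI[g] = \int g \, d\nu$. For $t>0$ we have $g \leq t + g \mathbf{1}_{g>t}$, and therefore
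\begin{equation}
\label{eq:cut}
S_j(\cI[g]) \leq jt + \int_{g>t} g \, d\nu .
\end{equation}

Let $E_R(z)$ be the number of pairs $\pm v$ of primitive vectors in $\Lambda_z$ with $|v| \leq R$. It is the sum over $\Gamma_P \backslash \Gamma$ of the indicator function of $\det y \geq R^{-3}$. Unfold this sum, apply \eqref{eq:ParsevalY} and \eqref{eq:Fourier}, and change variables $(my_1,ny_2) \mapsto y$. This gives
\begin{equation}
\label{eq:unfold}
\cI[E_R](\bb) = c^2 \sum_{m,n \geq 1} \int_{\det y \geq m^2n/R^3} \Big| \sum_{F \in \cF} b_F \omega_F^{-1/2} \lambda_F(m,n) W_F(y) \Big|^2 \dy .
\end{equation}
We use this identity in both directions.

\begin{mylemma}
\label{lemma:GtoE}
For each $X \geq 1$ there is $R \asymp (X/D)^{1/3}$ such that $S_j(G(X)) \ll D \, S_j(\cI[E_R])$ for all $j$.
\end{mylemma}
\begin{proof}
For $\eta>0$ put $\alpha_F = \int_{\det y \geq \eta D} W_F \overline{W_*} \det y \dy$. On the complementary region we have $\det y \leq (\eta D)^{1/4} (\det y)^{3/4}$. By Cauchy's inequality and \eqref{eq:Wmoments}, the integral over that region is $O(\eta^{1/4})$. So the lower bound in \eqref{eq:Wmoments} lets us fix $\eta=\eta(K)$ with $|\alpha_F| \gg 1$ for all $F \in \cF$.

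Since $\int |W_*|^2 (\det y)^2 \dy \ll D$, Cauchy's inequality gives
\[
\Big| \sum_F \alpha_F b_F \omega_F^{-1/2} \lambda_F(m,n) \Big|^2 \ll D \int_{\det y \geq \eta D} \Big| \sum_F b_F \omega_F^{-1/2} \lambda_F(m,n) W_F(y) \Big|^2 \dy .
\]
Sum over $m^2n \leq X$ and take $R^3 = X/(\eta D)$. By \eqref{eq:unfold} we obtain $G(X;(\alpha_F b_F)) \ll D \, \cI[E_R](\bb)$. The lemma follows, because the map $(b_F) \mapsto (b_F/\alpha_F)$ has bounded norm.
\end{proof}

\begin{mylemma}
\label{lemma:EtoG}
For all $r>0$,
\begin{equation}
\label{eq:EtoG}
\int_{\cX} E_r \, d\nu \ll \frac{1}{D} \sum_{X = 2,4,8,\dots} \tr G(X) \, \min\Big\{ \Big(\frac{Dr^3}{X}\Big)^{3/4}, \Big(\frac{Dr^3}{X}\Big)^{3} \Big\}.
\end{equation}
\end{mylemma}
\begin{proof}
By \eqref{eq:Wmoments}, $\int_{\det y \geq Y} |W_F|^2 \dy \ll D^{-1}(D/Y)^a$ for $a=\frac34$ and for $a=3$. Take the trace of \eqref{eq:unfold}, and group together the terms with $X/2 \leq m^2n < X$.
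\end{proof}

\section{The upper bound}
\label{section:upper}
Let $\ell_1 \leq \ell_2 \leq \ell_3$ be the successive minima of $\Lambda_z$, regarded as functions on $\cX$. By Minkowski's second theorem, $\ell_1\ell_2\ell_3 \asymp 1$. If $R<\ell_2$ then $E_R \leq 1$. If $R \geq \ell_2$ then $E_R \ll \prod_i (1+R/\ell_i) \ll R^2\ell_3+R^3$. In both cases
\[
E_R \ll 1 + R^3 + \min\big(R^2 \ell_3,\ R^3 \ell_3/\ell_2\big).
\]
Lemma \ref{lemma:GtoE} now shows that
\begin{equation}
\label{eq:twobounds}
S_j(G(X)) \ll j(D+X) + \min\Big( D^{1/3}X^{2/3} S_j(\cI[\ell_3]),\ X S_j(\cI[\ell_3/\ell_2]) \Big).
\end{equation}
We treat the last form by the familiar Poincar\'e inequality for cuspidal functions.

\begin{mylemma}
\label{lemma:gradient}
We have $\cI[\ell_3/\ell_2](\bb) \ll T |\bb|^2$.
\end{mylemma}
\begin{proof}
Let $\phi = \sum b_F F$, and let $e_{ij}$ denote the matrix units. Write the unipotent part of $z$ as $(I+u_2e_{12}+u_3e_{13})(I+x_1e_{23})$. Let $\mathfrak{S}$ be the Siegel set $|u_2|,|u_3|,|x_1| \leq \frac12$, $y_1,y_2 \geq \frac{\sqrt3}{2}$. It covers $\cX$ with bounded multiplicity, and $\ell_3/\ell_2 \asymp y_2$ on it. We have
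\[
z^{-1}e_{12}z = \frac{e_{12}}{y_2} + \frac{x_1 e_{13}}{y_1y_2}, \qquad z^{-1}e_{13}z = \frac{e_{13}}{y_1y_2}.
\]
So on $\mathfrak{S}$ the vector fields $\partial/\partial u_2$ and $\partial/\partial u_3$ have length $O(1/y_2)$ in the invariant metric.

By cuspidality, $\phi$ has mean zero over $(u_2,u_3) \in \mr^2/\mz^2$. Expanding it in a Fourier series on this torus, we get
\[
\int_{\mathfrak{S}} y_2^2 |\phi|^2 dz \ll \int_{\mathfrak{S}} y_2^2 \Big( \Big|\frac{\partial \phi}{\partial u_2}\Big|^2 + \Big|\frac{\partial \phi}{\partial u_3}\Big|^2 \Big) dz \ll \int_{\cX} |\nabla \phi|^2 dz \ll T^2 |\bb|^2 .
\]
The last step holds because each $F \in \cF$ has Laplace eigenvalue $O(T^2)$. Cauchy's inequality finishes the proof.
\end{proof}

\begin{myprop}
\label{prop:upper}
For all $X \geq 1$ and $j \geq 1$,
\begin{equation}
\label{eq:upper}
S_j(G(X)) \ll j(D+X) + \min\big( jTX,\ (DXj)^{2/3} \big).
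\end{equation}
Moreover,
\begin{equation}
\label{eq:trace}
|\cF| \ll D, \qquad \tr G(X) = \sum_{F \in \cF} \frac{1}{\omega_F} \sum_{m^2n \leq X} |\lambda_F(m,n)|^2 \ll DX .
\end{equation}
\end{myprop}
\begin{proof}
We may assume that $\cF$ is nonempty. Put
\[
A = 1+\sup_{X \geq 1} \frac{\tr G(X)}{DX}.
\]
This is finite, since $\cF$ is finite and $\sum_{n \leq X} r_F(n) \ll_F X$. We shall show that $A \ll 1$. By Lemma \ref{lemma:EtoG},
\[
\nu(\ell_1 \leq r) \leq \int E_r \, d\nu \ll ADr^3 \qquad (r>0).
\]

Passing to the dual lattice defines an involution of $\cX$. It carries $F$ to a form with Hecke eigenvalues $\lambda_F(n,m) = \overline{\lambda_F(m,n)}$. By multiplicity one, this form is a multiple of $\overline{F}$. So the involution preserves $\nu$. The dual of $\Lambda_z$ has first minimum $\asymp 1/\ell_3(z)$. It follows that $\nu(\ell_3>t) \ll ADt^{-3}$ for all $t>0$.

Now \eqref{eq:cut}, with $t=(AD/j)^{1/3}$, gives
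\[
S_j(\cI[\ell_3]) \ll jt + ADt^{-2} \ll (AD)^{1/3} j^{2/3}.
\]
Inserting this and Lemma \ref{lemma:gradient} into \eqref{eq:twobounds}, we obtain
\begin{equation}
\label{eq:upperA}
S_j(G(X)) \ll j(D+X) + \min\big( jTX,\ A^{1/3}(DXj)^{2/3} \big).
\end{equation}

We feed this back into the trace. The choice $j=\lceil 2X \rceil$ shows that
\begin{equation}
\label{eq:traceA}
\tr G(X) \ll A^{1/3} X(D+X).
\end{equation}
By Minkowski's first theorem, $E_2 \geq 1$ everywhere. So \eqref{eq:EtoG} and \eqref{eq:traceA} give
\begin{equation}
\label{eq:sizeA}
|\cF| = \nu(\cX) \leq \int E_2 \, d\nu \ll A^{1/3} D.
\end{equation}
For $X \geq D$, take $j=|\cF|$ in \eqref{eq:upperA}. This yields
\[
\tr G(X) \ll A^{1/3}DX + A^{5/9} D^{4/3}X^{2/3} \ll A^{5/9} DX .
\]
For $X \leq D$ the final bound follows from \eqref{eq:traceA}. Hence $A \ll A^{5/9}$, and so $A \ll 1$. The proposition now follows from \eqref{eq:upperA}, \eqref{eq:sizeA} and the definition of $A$.
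\end{proof}

Since $\sigma_j \leq S_j(G(2N))/j$, this proves \eqref{eq:main}. The bound for the number of nonzero eigenvalues follows from $|\cF| \ll D$.

\section{Lower bounds for short and long sums}
For the rest of the paper, fix a smooth function $0 \leq w \leq 1$ that is supported in $[1,2]$ and equals $1$ on $[\frac54,\frac74]$. We first reverse the large sieve inequality for short sums, up to an error of small trace.

\begin{myprop}
\label{prop:short}
There is an absolute constant $C$ with the following property. For $1 \leq J \leq D$ there is a nonnegative Hermitian form $\cB$ in $\ba=(a_n)_{n \leq J}$ such that
\begin{equation}
\label{eq:short}
|\ba|^2 \leq \frac{C}{D} \sum_{F \in \cF} \frac{1}{\omega_F} \Big| \sum_{n \leq J} a_n \lambda_F(1,n) \Big|^2 + \cB(\ba),
\qquad
\tr \cB \leq CJ \Big( \Big(\frac{J}{D}\Big)^{1/4} + \frac1K \Big).
\end{equation}
\end{myprop}
\begin{proof}
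By \eqref{eq:Stade}, $|W_*|^2 \det y \dy$ is a probability measure. By \eqref{eq:Wmoments} with $a=\frac34$ and $a=2$, at least half of its mass lies in $D/C_1 \leq \det y \leq C_1D$, for some absolute $C_1$. Fix a smooth $0 \leq \psi \leq 1$ that equals $1$ on $[C_1^{-1},C_1]$ and is supported in $[(2C_1)^{-1},2C_1]$. Put
\[
f(y) = D^{1/2} W_*(y) \, \psi(\det y/D), \qquad \text{so that} \qquad \|f\|^2 := \int |f|^2 \dy \asymp 1.
\]
This function has the decay required in Section \ref{section:spectral}. Define $\varphi$ and $P$ by \eqref{eq:Poincare}. We estimate $\int_{\cX} |P|^2$ from below and from above.

\emph{Lower bound.} Let $\Phi(z) = \sum_{\gamma \in \Gamma_\infty \backslash \Gamma_P} \varphi(\gamma z)$, so that $P(z) = \sum_{\gamma \in \Gamma_P \backslash \Gamma} \Phi(\gamma z)$. The only nonzero coefficient $\Phi_m$ with $m \geq 0$ is
\[
\Phi_1(x_2,y) = 2y_1y_2 \sum_{n \leq J} a_n f(y_1,ny_2) \cos(2\pi nx_2).
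\]
Thus $\int_{\cY} |\Phi|^2 dz = \|f\|^2 |\ba|^2$, by \eqref{eq:ParsevalY}. Also $\Phi$ is supported on $|v_z| \leq r$, where $r^3 = 2C_1J/D$.

Let $\hgt(z)$ be the largest imaginary part in the $SL_2(\mz)$-orbit of $x_2+iy_2$. The projection of $\Lambda_z$ orthogonal to $v_z$ has first minimum $(|v_z| \hgt(z))^{-1/2}$. Consider the subset of $\cY$ on which $|v_z| \leq r$ and $\hgt(z)<r^{-3}$. There this minimum exceeds $r$, so $\pm v_z$ are the only primitive vectors of length at most $r$. Therefore this subset injects into $\cX$, and $P=\Phi$ on it. Consequently
\begin{equation}
\label{eq:Plower}
\int_{\cX} |P|^2 dz \geq \|f\|^2 |\ba|^2 - \cB_0(\ba), \qquad \cB_0(\ba) = \int_{z \in \cY,\ \hgt(z) \geq r^{-3}} |\Phi|^2 dz .
\end{equation}

We bound $\tr \cB_0$ by means of \eqref{eq:ParsevalY}. Suppose that $y_2<r^{-3} \leq \hgt(z)$. Then there is an integer $1 \leq k \leq (r^3/y_2)^{1/2}$ for which $kx_2$ is within $(r^3y_2)^{1/2}$ of an integer. Such $x_2 \in [0,1]$ have measure at most $2r^3$. Hence
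\[
\tr \cB_0 \ll Jr^3 + \sum_{n \leq J} \int_{y_2 \geq nr^{-3}} |f|^2 \dy .
\]
On the support of $f$ we have $y_2^{3/2} \asymp D^{-1/2} y_1y_2^2$. By symmetry, $\int |W_*|^2 y_1y_2^2 \dy = 1$. So $\int |f|^2 y_2^{3/2} \dy \ll D^{1/2}$, and
\[
\tr \cB_0 \ll Jr^3 + D^{1/2} r^{9/2} \ll J (J/D)^{1/2}.
\]

\emph{Upper bound.} By \eqref{eq:Wdecay}, the weight in \eqref{eq:spectral} satisfies $h(\mu) \ll D^{-1}(1+\|\im \mu-\tau\|_\infty)^{-20}$. Therefore
\begin{equation}
\label{eq:Pupper}
\int_{\cX} |P|^2 dz \ll \frac1D \sum_{F \in \cF} \frac{1}{\omega_F} \Big| \sum_{n \leq J} a_n \overline{\lambda_F(1,n)} \Big|^2 + \cB_1(\ba) + \cB_2(\ba).
\end{equation}
Here $\cB_1$ is the contribution to \eqref{eq:spectral} of the cusp forms outside $\cF$, and $\cB_2$ is that of the Eisenstein series.

Cover the cusp forms outside $\cF$ by families $\cF(\tau',1)$, where the points $\tau'$ are $1$-separated and $\|\tau'-\tau\|_\infty \geq K-1$. The value of $D$ attached to $\tau'$ is $\ll D(1+\|\tau'-\tau\|_\infty)^3$. Applying \eqref{eq:trace} to each family gives
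\[
\tr \cB_1 \ll J \sum_{\tau'} (1+\|\tau'-\tau\|_\infty)^{-17} \ll J/K .
\]
By the Weyl law for $SL_2(\mz)$, the Eisenstein series with $\|\im\mu_\pi-\tau'\|_\infty \leq 1$ have mass $\ll (1+\|\tau'\|_\infty)^{1+\varepsilon}$ for the measure $\omega_\pi^{-1} d\pi$. Since $T \leq D^{1/2}$ and $J \leq D$, it follows that
\[
\tr \cB_2 \ll D^{-1} T^{1+\varepsilon} J^{1+7/32+\varepsilon} \ll J D^{-1/4}.
\]
Now compare \eqref{eq:Plower} with \eqref{eq:Pupper}, and replace $\ba$ by its complex conjugate.
\end{proof}

For long sums we use the pole of the Rankin--Selberg $L$-function.
\begin{mylemma}
\label{lemma:long}
There is an absolute $c'>0$ such that $\tr G_1(N) \geq c' |\cF| N - O_K(D^{9/8}N^{7/8})$.
\end{mylemma}
\begin{proof}
For $X>0$ write
\[
\sum_n r_F(n) w(n/X) = \widetilde{w}(1) \omega_F X + \mathcal{R}_F(X).
\]
By \eqref{eq:trace} we have $\sum_F \omega_F^{-1} \sum_{n \leq Y} r_F(n) \ll_K DY$ for all $Y>0$. Together with $|\cF| \ll_K D$, this gives $\sum_F \omega_F^{-1} |\mathcal{R}_F(X)| \ll_K DX$.

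On the other hand, the functional equation gives
\[
\mathcal{R}_F(X) = \sum_n r_F(n) \frac{1}{2\pi i} \int_{(2)} \widetilde{w}(1-s) \frac{\gamma(s,\mu_F,\mu_F)}{\gamma(1-s,\mu_F,\mu_F)} X^{1-s} n^{-s} ds .
\]
For $\frac34 \leq \re s \leq 2$, the ratio of gamma factors is holomorphic and is $\ll_K D^{2\re s-1}(1+|s|)^{O(1)}$. Move the contour to $\re s=\frac34$ when $n \leq D^2/X$. We get
\[
\sum_F \frac{|\mathcal{R}_F(X)|}{\omega_F} \ll_K \frac{X}{D} \sum_F \frac{1}{\omega_F} \sum_n r_F(n) \min\Big\{ \Big(\frac{D^2}{nX}\Big)^{3/4}, \Big(\frac{D^2}{nX}\Big)^{2} \Big\} \ll_K D^2 .
\]
The two estimates combine to give $\sum_F \omega_F^{-1} |\mathcal{R}_F(X)| \ll_K D^{9/8}X^{7/8}$.

A direct computation with the Satake parameters shows that
\[
\sum_n \frac{|\lambda_F(1,n)|^2}{n^{s}} = L(s,F \otimes \overline{F}) \sum_k \frac{\xi_F(k)}{k^{s}},
\]
where
\[
\sum_k \frac{\xi_F(k)}{k^s} = \prod_p \Big( (1-p^{-3s})^2 - |\lambda_F(1,p)|^2 p^{-2s}(1-p^{-s})^2 \Big).
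\]
We have $\frac57-\frac74<-1$. So \eqref{eq:KS} gives $|\xi_F(k)| \leq \xi(k)$, for a function $\xi$ independent of $F$ with $\sum_k \xi(k)k^{-7/8}<\infty$. At $s=1$ the Euler factor equals
\[
p^{-2}(1-p^{-1})^2 \big( (p+1+p^{-1})^2 - |\lambda_F(1,p)|^2 \big).
\]
By \eqref{eq:KS} this is $1+O(p^{-9/7})$, and it has a positive lower bound independent of $F$. Hence $\sum_k \xi_F(k)/k \gg 1$. The lemma now follows on summing over $F$ the identity
\[
\frac{1}{\omega_F} \sum_n |\lambda_F(1,n)|^2 w\Big(\frac nN\Big) = \widetilde{w}(1) N \sum_k \frac{\xi_F(k)}{k} + \sum_k \xi_F(k) \frac{\mathcal{R}_F(N/k)}{\omega_F}. \qedhere
\]
\end{proof}

\section{Lower bound via character twists}
In this section we produce the large eigenvalues. We use Gallagher's inequality \cite[Theorem 3]{Ga}: for $Q,H \geq 1$, $t_0 \in \mr$ and $\sum |c_n|<\infty$,
\begin{equation}
\label{eq:Gallagher}
\sum_{q \leq 2Q} \ \sumstar_{\chi \bmod q} \int_{|t-t_0| \leq H} \Big| \sum_n c_n \chi(n) n^{\pm it} \Big|^2 dt \ll \sum_n (Q^2H+n) |c_n|^2 .
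\end{equation}
The star restricts the sum to primitive characters.

\begin{myprop}
\label{prop:twist}
For every sufficiently large $K$ there is $C_2 = C_2(K) \geq 1$ with the following property. If $U \geq C_2$, and $J$ is an integer with
\begin{equation}
\label{eq:Jrange}
C_2 \max\Big(1, \frac{TU^2}{N}\Big) \leq J \leq \frac{1}{C_2} \min\Big(D, \frac{N^2}{D}\Big),
\end{equation}
then $S_J(G_1(N)) \gg_K (DNJ)^{2/3}$.
\end{myprop}
\begin{proof}
We choose $\eta>0$ small in terms of $K$, and then $C_2$ large in terms of $K$ and $\eta$. Once $U>2K+1$, the parameters of each $F \in \cF$ have distinct imaginary parts. By admissibility, $\mu_l(F) = i(\tau_l+\delta_l)$ with $\delta_l$ real and $|\delta_l| \leq K$.

\emph{The harmonics.} Let $-t_0$ be the midpoint of the shorter of the intervals $[\tau_3,\tau_2]$ and $[\tau_2,\tau_1]$. Put $\theta_l = |t_0+\tau_l|/2\pi$. Then $\theta_l \gg U$ and $\theta_1\theta_2\theta_3 \asymp TU^2$. Define
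\[
Q = \Big(\frac{NJ}{\theta_1\theta_2\theta_3}\Big)^{1/3}, \qquad H = \eta U, \qquad Z = Q^2H \asymp \eta \frac{(NJ)^{2/3}}{D^{1/3}} .
\]
By \eqref{eq:Jrange}, $Q$ and $J$ are as large as we please, and $J \leq (DN)^{1/2}$. For large $C_2$ we also have
\begin{equation}
\label{eq:Zrange}
H \geq 1, \qquad 8J \leq D, \qquad J \leq Z \ll N .
\end{equation}

Let $\int_{\chi,t}$ denote the sum over primitive $\chi$ of modulus $q \in [Q,2Q]$, combined with the integral over $|t-t_0| \leq H$. For a function $M(F,\chi,t)$ write $\|M\|^2 = \sum_{F \in \cF} \int_{\chi,t} |M|^2$. We shall take
\[
M(F,\chi,t) = \omega_F^{-1/2} \sum_n \frac{\lambda_F(1,n) \chi(n)}{n^{1/2+it}} w\Big(\frac nN\Big).
\]
By \eqref{eq:Gallagher} and \eqref{eq:Zrange}, every $\bb \in \mc^{\cF}$ satisfies
\begin{equation}
\label{eq:MtoG}
\int_{\chi,t} \Big| \sum_F b_F M(F,\chi,t) \Big|^2 \ll G_1(N;\bb).
\end{equation}

\emph{The dual sum.} For real $x$ with $|x|$ large, and $-1 \leq \re s \leq \frac14$, we have
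\[
g_\kappa(ix+s) = g_\kappa(ix) \Big(\frac{|x|}{2\pi}\Big)^{-s} \Big( 1+O\Big(\frac{(1+|s|)^3}{|x|}\Big) \Big).
\]
For $|s| \leq |x|^{1/2}$ this is Stirling's formula. For larger $s$ it follows from the bound $g_\kappa(ix+s) \ll (1+|x+\im s|)^{-\re s}$.

Apply this with $x=t+\tau_l$, and with $s+i\delta_l$ in place of $s$. Since $|t+\tau_l| = 2\pi\theta_l(1+O(\eta))$ and $1/U \leq \eta$, we obtain
\[
\epsilon_\chi q^{-3it} \prod_{l=1}^3 g_\kappa(s+it+\mu_l(F)) = \alpha_F \, \beta(\chi,t) \, (\theta_1\theta_2\theta_3)^{-s} (1+\mathcal{E}).
\]
Here $\alpha_F = \prod_l \theta_l^{-i\delta_l}$ and $\beta(\chi,t) = \epsilon_\chi q^{-3it} \prod_l g_\kappa(it+i\tau_l)$ have modulus one. The error $\mathcal{E} = \mathcal{E}(F,\chi,t,s)$ is holomorphic in $s$ in the strip, and $\mathcal{E} \ll_K \eta(1+|s|)^9$. Mellin inversion and \eqref{eq:twistFE} now give
\[
M(F,\chi,t) = \frac{\alpha_F \beta(\chi,t)}{\omega_F^{1/2}} \sum_n \frac{\overline{\lambda_F(1,n)\chi(n)}}{n^{1/2-it}} \, \frac{1}{2\pi i} \int_{(-1)} \widetilde{w}(s) \Big(\frac{Q^3n}{q^3J}\Big)^s (1+\mathcal{E}) \, ds .
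\]
Write $M=M_0+M_1$, according to the two terms of $1+\mathcal{E}$.

In $M_1$, move the contour to $\re s=\frac14$ for the terms with $n \leq J$. The factors $\mathcal{E}$ and $(Q/q)^{3s}$ do not depend on $n$. So we may bound them pointwise, apply Minkowski's inequality in $s$, and then use \eqref{eq:Gallagher}. With \eqref{eq:trace} and $J \leq Z$, this gives
\begin{equation}
\label{eq:M1}
\|M_1\|^2 \ll_K \eta^2 \sum_{F \in \cF} \frac{1}{\omega_F} \sum_n (Z+n) \frac{|\lambda_F(1,n)|^2}{n} \min\Big\{ \Big(\frac nJ\Big)^{1/2}, \Big(\frac Jn\Big)^2 \Big\} \ll_K \eta^2 DZ .
\end{equation}

\emph{The main term.} We have
\begin{equation}
\label{eq:M0}
\overline{M_0(F,\chi,t)} = \frac{\overline{\alpha_F \beta(\chi,t)}}{\omega_F^{1/2}} \sum_n a_n(\chi,t) \lambda_F(1,n),
\qquad
a_n(\chi,t) = \frac{\chi(n)}{n^{1/2+it}} w\Big(\frac{q^3J}{Q^3n}\Big).
\end{equation}
The vector $\ba=\ba(\chi,t)$ is supported on $J/2 \leq n \leq 8J$. Proposition \ref{prop:short}, with $8J$ in place of $J$, gives
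\[
\|M_0\|^2 \geq \frac DC \int_{\chi,t} \big( |\ba|^2 - \cB(\ba) \big).
\]

The weight $w$ in \eqref{eq:M0} equals $1$ when $Q \leq q \leq 1.01Q$ and $0.6J \leq n \leq 0.7J$. As $Q$ and $J$ are large and $6/\pi^2>0.6$, at least $60\%$ of these pairs $(q,n)$ are coprime. If $q \not\equiv 2 \pmod 4$, there are $\gg q \prod_{p \mid q}(1-1/p)^2$ primitive characters modulo $q$. Since $\prod_{p \mid q}(1-1/p)^{-1}$ has bounded mean, at least $70\%$ of our moduli carry $\gg Q$ primitive characters. Thus at least $30\%$ of the pairs have both properties, and $\int_{\chi,t} |\ba|^2 \gg Z$.

Next write $\cB(\ba) = \sum_k |\sum_n d_{k,n}a_n|^2$, where $\sum_{k,n} |d_{k,n}|^2 = \tr \cB$. Restrict to $n \geq J/2$, separate $q$ from $n$ by Mellin inversion on the line $\re s=0$, and apply \eqref{eq:Gallagher}. This gives
\[
\int_{\chi,t} \cB(\ba) \ll \frac ZJ \tr \cB \ll Z \big( C_2^{-1/4} + K^{-1} \big).
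\]
The constants in these two estimates are absolute. So for large $K$ and $C_2$ we have $\|M_0\|^2 \gg DZ$, again with an absolute constant. By \eqref{eq:M1}, we can choose $\eta=\eta(K)$ so that $\|M_1\| \leq \frac12 \|M_0\|$.

\emph{Conclusion.} By \eqref{eq:M0}, all the vectors $\overline{M_0(\cdot,\chi,t)} \in \mc^{\cF}$ lie in the span of the $8J$ vectors
\[
\big(\overline{\alpha_F} \, \omega_F^{-1/2} \lambda_F(1,n)\big)_{F \in \cF}, \qquad n \leq 8J.
\]
Let $(\bb_k)$ be an orthonormal basis of this span. Use Parseval's identity for $M_0$, Bessel's inequality for $M_1$, and then \eqref{eq:MtoG}. We find
\[
DZ \ll \big(\|M_0\|-\|M_1\|\big)^2 \leq \sum_k \int_{\chi,t} \Big| \sum_F b_{k,F} M(F,\chi,t) \Big|^2 \ll \sum_k G_1(N;\bb_k).
\]
The right side is at most $S_{8J}(G_1(N)) \leq 8 S_J(G_1(N))$, and $DZ \asymp \eta (DNJ)^{2/3}$.
\end{proof}

\section{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
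Only \eqref{eq:mainlower} remains. Fix a large absolute constant $K_1$, and then a much larger absolute constant $U_1$. Assume at first that $K=K_1$ and $U \geq U_1$. All constants are then absolute. Write $S_j = S_j(G_1(N))$.

We first claim that
\begin{equation}
\label{eq:tracelower}
\tr G_1(N) \gg DN \qquad (N \geq 1).
\end{equation}
There are three ranges to consider.

Suppose $N \leq c_1D$, where $c_1$ is small. Take $J=2N$ in Proposition \ref{prop:short}, so that $\tr \cB \leq N/4$. Sum \eqref{eq:short} over the standard basis vectors indexed by $N \leq n \leq 2N$. There are at least $N/2$ of them, and \eqref{eq:tracelower} follows.

Now take $N=c_1D$, and compare this result with \eqref{eq:upper} for $j=|\cF|$. We get $D^2 \ll D|\cF| + D^{4/3}|\cF|^{2/3}$, and hence $|\cF| \gg D$. So Lemma \ref{lemma:long} gives \eqref{eq:tracelower} for $N \geq C_3D$, where $C_3$ is large.

Finally, suppose $c_1D \leq N \leq C_3D$. Since $TU^2 \leq D$ and $D$ is large, the integer $J=\lfloor c_1^2D/C_2 \rfloor$ satisfies \eqref{eq:Jrange}. Proposition \ref{prop:twist} gives $\tr G_1(N) \geq S_J \gg D^2$. This proves the claim.

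Let $1 \leq j \leq \min(D,N)$. The rank of $G_1(N)$ is $O(\min(D,N))$, and $S_j/j$ is nonincreasing. So \eqref{eq:tracelower} implies
\[
S_j/j \gg DN/\min(D,N) \gg D+N.
\]
Let $J$ be the least integer with $J \geq \max(j, C_2, C_2TU^2/N)$. Since $(DN)^{2/3}(TU^2/N)^{-1/3} = TN$, we have
\[
(DN)^{2/3} J^{-1/3} \asymp \min\big(TN,\ (DN)^{2/3}j^{-1/3}\big).
\]
If $J$ satisfies the upper bound in \eqref{eq:Jrange}, then Proposition \ref{prop:twist} gives $S_j/j \geq S_J/J \gg (DN)^{2/3}J^{-1/3}$. If it does not, then $(DN)^{2/3}J^{-1/3} \ll D^{1/3}N^{2/3}+D \ll D+N$. Together with \eqref{eq:upper}, this shows that
\begin{equation}
\label{eq:KyFanTwoSided}
S_j \asymp jB(j) \qquad (1 \leq j \leq \min(D,N)).
\end{equation}

In particular, $\sigma_1 \gg B(1)$. For an integer $L \geq 1$ we have $B(Lj) \geq L^{-1/3}B(j)$. So if $L$ is a large constant and $Lj \leq \min(D,N)$, then \eqref{eq:KyFanTwoSided} gives
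\[
Lj\sigma_j \geq S_{Lj}-S_j \geq jB(j).
\]
This is \eqref{eq:mainlower}.

For general $\tau$, put $\tau' = \tau+(U_1,0,-U_1)$ and $K_0=K_1+U_1$. If $K \geq K_0$, then $\cF(\tau,K)$ contains $\cF(\tau',K_1)$, and the argument above applies to the latter family. The values of $T$ and $D$ at $\tau'$ are comparable to those at $\tau$. Enlarging the family can only increase the forms \eqref{eq:form1} and \eqref{eq:form2}, and so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
Put $Y=\min(D,N)$. For $p<3$,
\[
\sum_{j \ll Y} \big((DN)^{2}/j\big)^{p/3} \ll_p Y \big((DN)^2/Y\big)^{p/3} \leq Y(D+N)^p .
\]
So the first claim follows from Theorem \ref{thm:main}. The left side of \eqref{eq:HS} equals $\sum_j \sigma_j^2$ for the form \eqref{eq:form1}. If $N=D$, then $B(j)^3 \asymp D^4/j$ for $j \ll D$, because $D \leq T^3$. This gives the last claim.
\end{proof}

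\begin{proof}[Proof of Corollary \ref{cor:full}]
The cusp forms are covered by \eqref{eq:norm}. By Cauchy's inequality, the minimal parabolic series contribute $O_K(T^\varepsilon N^{1+\varepsilon}|\ba|^2)$.

For the maximal parabolic series, $t$ and $t_u$ each lie in $O_K(1)$ unit intervals, and $t_u \ll_K T$. We use Jutila's large sieve \cite{Ju}, which gives, for $X,Y \geq 1$,
\[
\sum_{Y \leq t_u \leq Y+1} \Big| \sum_{d \leq X} c_d \lambda_u(d) \Big|^2 \ll (X+Y)^{1+\varepsilon} \sum_{d \leq X} |c_d|^2 .
\]
Fix $t$, and split the variable $d_1$ in $\lambda_\pi(1,n)$ into dyadic ranges $X/2<d_1 \leq X$ with $1 \leq X \ll N$. In each range take $c_d = d^{-it}\sum_{d_2} a_{dd_2} d_2^{2it}$. Cauchy's inequality and the divisor bound give $\sum |c_d|^2 \ll N^{1+\varepsilon}X^{-1}|\ba|^2$. Since $(T+X)N/X \ll TN$, the corollary follows.
\end{proof}

\section{Loose ends}
We close with some questions that are not settled here.
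\begin{enumerate}
\item We have kept $K$ fixed. How do the eigenvalues $\sigma_j$ behave when $K$ grows with $T$?
\item Our lower bounds require $K \geq K_0$. Do they hold for every box of a fixed positive size, once the box is far enough from the walls?
\item When $N/D$ tends to a positive limit, do the numbers $\sigma_j/D$ have a limiting distribution, as in \cite{BR}? By Theorem \ref{thm:main}, such a distribution would have to give mass $\asymp x^{-3}$ to $[x,\infty)$ for large $x$.
\item What are the eigenvalues in higher rank? Proposition \ref{prop:upper} uses the fact that a plane in a lattice of rank three is a vector in the dual lattice. Sublattices of intermediate rank would need another argument.
\end{enumerate}

\end{document}
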